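\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{rem}[defi]{Remark}
\newtheorem{conj}[defi]{Conjecture}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\D}{D^b}
\DeclareMathOperator{\K}{K^b}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\RGamma}{R\Gamma}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\stsh}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title[Commutative and non-commutative crepant resolutions]{Commutative and non-commutative crepant resolutions need not be derived equivalent}
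\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Van den Bergh conjectured that a crepant resolution and a non-commutative crepant resolution of the same Gorenstein variety are derived equivalent.
We disprove this in every dimension $n \geq 7$.
Our variety is affine, terminal and \'etale locally toric, and it has exactly two projective crepant resolutions, both with tilting bundles.
We construct a non-commutative crepant resolution that is derived equivalent to them Zariski locally, but not globally.
The obstruction is a quadratic relation among the multiplicities of an invertible Fourier--Mukai kernel.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
A normal Gorenstein affine variety $X = \Spec R$ may be resolved crepantly in two senses.
One is by a smooth variety $Y \to X$.
The other is by a \textit{non-commutative crepant resolution} (= NCCR), that is, an algebra $\End_R(M)$, with $M$ reflexive, that is maximal Cohen--Macaulay over $R$ and has finite global dimension.
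Van den Bergh extended the conjecture of Bondal and Orlov \cite{BO02} to cover both.

\begin{conj}[{\cite[Conjecture 4.6]{VdB04b}}] \label{conj}
All crepant resolutions of $X$, commutative or not, are derived equivalent.
\end{conj}

This article concerns the \textit{mixed case} of the conjecture, which compares a variety with an algebra.
It is the general form of the derived McKay correspondence \cite{BKR01}: the skew group algebra of a finite subgroup of $\mathrm{SL}_n$ is an NCCR of the quotient singularity.

For projective resolutions, the conjecture holds in dimension at most three \cite{Bri02, VdB04a, VdB04b}; see also \cite{IW13}.
In higher dimensions the evidence comes from tilting bundles, whose endomorphism algebras are NCCRs that are derived equivalent to $Y$ by construction.
Such bundles exist on conical symplectic resolutions \cite{Kal08} and on generic quotients of quasi-symmetric representations \cite{SVdB17, HLS20}.
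Their behavior under deformations was studied in \cite{Kar18, Har17b}.
These results treat particular NCCRs, and leave open whether \textit{every} NCCR has the derived category of $Y$.

Recently Hu and Schimpf \cite{HS26} disproved Kuznetsov's stronger conjecture that all strongly crepant categorical resolutions are equivalent.
They reglue $\D(Y)$ along a spherical twist over the intersection of two open sets.
This produces a triangulated category rather than an NCCR, so it does not decide Conjecture \ref{conj}.

\subsection{Results}
We show that the mixed case is false.

\begin{thm}[= Propositions \ref{prop X}, \ref{prop glue} and Theorem \ref{thm main}] \label{thm intro}
For every $n \geq 7$ there are an $n$-dimensional affine variety $X = \Spec R$ with terminal Gorenstein singularities and an NCCR $\Lambda'$ of $R$ with the following properties.
\begin{enumerate}
\item[(1)] $X$ is \'etale locally toric and has exactly two projective crepant resolutions $Y^+$ and $Y^-$.
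They are small, and they carry tilting bundles with the same endomorphism algebra $\Lambda$.
\item[(2)] $X$ is covered by two affine open sets, over each of which $\Lambda'$ is derived equivalent to $Y^{\pm}$.
\item[(3)] $\D(\Lambda')$ is equivalent neither to $\D(Y^+)$ nor to $\D(Y^-)$ as a $\CC$-linear triangulated category.
\end{enumerate}
\end{thm}

In the terminology of \cite{Har17b}, $Y^+$ and $Y^-$ are related by a good and strict tilting-type equivalence.
So the conjecture fails even where the commutative resolutions behave as well as one could ask.

The variety is explicit.
Let $R_0$ be the degree zero part of $\CC[x_i, y_i, z_i, w_i]_{i=1,2}$ for the $\ZZ^2$-grading
\begin{equation} \label{grading}
\begin{gathered}
\deg x_1 = -\deg y_1 = (1,0), \qquad \deg x_2 = -\deg y_2 = (0,1), \\
\deg z_i = -\deg w_i = (1,-1).
\end{gathered}
\end{equation}
For $n = 7$, the ring $R$ is the subring of
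\[ R_0[t^{\pm 1}, u^{\pm 1}]/(u^2 - 1 - x_1y_1 - x_2y_2 - z_1w_1) \]
fixed by the involution $\sigma$ given by $x_1 \leftrightarrow x_2$, $y_1 \leftrightarrow y_2$, $z_i \leftrightarrow w_i$, $t \mapsto -t$, $u \mapsto u$.
The most singular locus of $X$ has two components $Z^+$ and $Z^-$, lying in $u = 1$ and $u = -1$.
The proof has three ingredients.

\vspace{2mm}
\noindent
\textbf{$\bullet$ Mutation.}
We apply an Iyama--Wemyss mutation \cite{IW14} to $\Lambda$ four times.
Away from $Z^+ \cup Z^-$ this returns to $\Lambda$ up to Morita equivalence, although the derived equivalence has picked up a spherical twist.
(Periodicity of this kind appears in \cite{Har17a} for Mukai flops.)
We obtain $\Lambda'$ by gluing $\Lambda$ near $Z^+$ to its mutation near $Z^-$.
The idea of regluing along a twist is taken from \cite{HS26}.
The mutation is what makes the result an NCCR.

\vspace{2mm}
\noindent
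\textbf{$\bullet$ Rigidity.}
Tilting complexes do not deform, so they are constant along the connected strata of $X$.
Hence a hypothetical equivalence near $Z^+$ can be compared with the same equivalence near $Z^-$.
The comparison shows that the twist would extend across $Z^+$.

\vspace{2mm}
\noindent
\textbf{$\bullet$ Multiplicities.}
On a double cover of $Y^+$, the twist takes place along two families of planes that meet transversally.
The support of the kernel of an extension has at most five components.
We prove that the multiplicities along the four non-diagonal ones satisfy
\[ m_{12} + m_{21} = k_1k_2 \]
(Theorem \ref{thm relation}).
The twist has $k_1 = k_2 = 1$, whereas $\sigma$ forces $m_{12} = m_{21}$.

\vspace{2mm}
The example is global in nature, as (2) shows.
It does not settle the mixed case over complete local rings or in dimensions four to six, and it does not contradict the conjecture of Bondal and Orlov for two commutative resolutions.

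\subsection{Plan of the article}
Section \ref{sect prelim} collects facts on tilting complexes.
Section \ref{sect local} treats the toric variety $\Spec R_0$, and Section \ref{sect global} constructs $X$ and $\Lambda'$.
We prove the relation among multiplicities in Section \ref{sect mult} and finish the proof of Theorem \ref{thm intro} in Section \ref{sect proof}.

\subsection{Notations}
The base field is $\CC$, and equivalences of triangulated categories are exact and $\CC$-linear.
\begin{enumerate}
\item[$\bullet$] $\D(Y)$, $\D(\Lambda)$ : the bounded derived categories of coherent sheaves on $Y$ and of finitely generated right $\Lambda$-modules.
\item[$\bullet$] $\add G$ : the category of direct summands of finite direct sums of copies of $G$.
\item[$\bullet$] $\K(\add M)$ : the homotopy category of bounded complexes in $\add M$.
\item[$\bullet$] $G_x$, $G_V$ : the localization at a point $x$ and the base change to a scheme $V$.
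\end{enumerate}

\section{Preliminaries} \label{sect prelim}

In this section, $\Spec R$ is any normal Gorenstein affine variety.

\subsection{Tilting complexes}
A \textit{tilting complex} is a perfect complex $G$ that classically generates the category of perfect complexes and satisfies $\Hom(G,G[i]) = 0$ for $i \neq 0$.
If $M$ gives an NCCR $\Lambda = \End_R(M)$, we identify $\K(\add M)$ with $\D(\Lambda)$ by $\Hom_R(M,-)$.

If $T$ is a tilting bundle on a small projective resolution $Y$ of $\Spec R$, then $H^0(Y,T)$ gives the NCCR $\End_Y(T)$, and $\RHom(T,-)$ is an $R$-linear equivalence $\D(Y) \simeq \D(\End_Y(T))$ \cite[Section 2.1]{Har17b}.

\begin{thm}[\cite{Ric91a, Kel93}] \label{thm Rickard}
Let $G$ be a tilting complex over a $\CC$-algebra $\Lambda$, and put $\Gamma = \End(G)$.
Then the center of $\Lambda$ maps isomorphically to the center of $\Gamma$.
There is a derived equivalence from $\Gamma$ to $\Lambda$ that sends $\Gamma$ to $G$, is linear over the center, and is \emph{standard}, i.e. given by an invertible complex of bimodules.
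\end{thm}

\begin{defi} \rm
Let $G$ and $H$ be finitely generated $R$-modules, or perfect complexes over a module-finite $R$-algebra.
For a closed point $x \in \Spec R$, we write $G \sim_x H$ if $\add G_x = \add H_x$.
\end{defi}

We have $G_x \in \add H_x$ if and only if the composition map
\[ \Hom(H,G) \otimes_R \Hom(G,H) \to \End(G) \]
is surjective at $x$.
Therefore $\sim_x$ is preserved by $R$-linear equivalences and can be checked on an \'etale cover.
Moreover, if $G \sim_x H$ for all $x$, then $\add G = \add H$.

\subsection{Iterated mutations}
Suppose that $M = M^{\flat} \oplus N$ gives an NCCR and that $R \in \add M^{\flat}$.
Put $N_0 = N$ and choose \textit{approximation sequences}
\[ 0 \to N_{i+1} \to Q_i \to N_i \to 0. \]
This means that $Q_i \in \add M^{\flat}$ and that the sequences stay exact under $\Hom_R(M^{\flat},-)$.
Put
\[ G_r := [\, Q_{r-1} \to \cdots \to Q_0 \to N \,] \in \K(\add M), \]
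placed in degrees $0, \dots, r$.
Its only cohomology is $H^0(G_r) = N_r$.
The following is a form of \cite[Theorems 6.8 and 6.10]{IW14}.

\begin{lem} \label{lem mutation}
\begin{enumerate}
\item[(1)] $M^{\flat} \oplus G_r$ is a tilting complex, $H^0$ induces an $R$-algebra isomorphism $\End(M^{\flat} \oplus G_r) \simeq \End_R(M^{\flat} \oplus N_r)$, and this algebra is an NCCR.
\item[(2)] Up to adding objects of $\add M^{\flat}$, the complex $G_r$ is independent of the choices. The same holds after any flat base change.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Hom(M^{\flat},G_i) = \Hom_R(M^{\flat},N_i)$.
So $Q_i \to G_i$ is a right $\add M^{\flat}$-approximation, and its cocone is $G_{i+1}$.
If $Q'_i \to G_i$ is another approximation with cocone $G'_{i+1}$, then the cocone of $Q_i \oplus Q_i' \to G_i$ is isomorphic to both $G_{i+1} \oplus Q'_i$ and $G'_{i+1} \oplus Q_i$.
Since flat base change preserves approximations, (2) follows.

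By \cite[Theorem 2.31]{AI12}, $G := M^{\flat} \oplus G_r$ is a classical generator with no self-extensions of positive degree.
The terms of $\mathcal{H} := \Hom^{\bullet}(G,G)$ are maximal Cohen--Macaulay, so the trace pairing gives $\mathcal{H} \simeq \RHom_R(\mathcal{H},R)$.
Hence $\mathcal{H}$ has no cohomology in negative degrees either, and $\End(G)$ is maximal Cohen--Macaulay.
The map $\End(G) \to \End_R(M^{\flat} \oplus N_r)$ is a map of reflexive modules that is bijective where $M$ is locally free, so it is bijective.
Finally, finiteness of the global dimension is a derived invariant.
\end{proof}

\subsection{Rigidity}
The next lemma is the standard rigidity of tilting objects; compare \cite{Ric91b, Kar18} and the proof of \cite[Proposition 1.5]{HS26}.

\begin{lem} \label{lem rigid}
Let $\Lambda$ be a module-finite algebra over a Noetherian local ring, and $\mathbf{c}$ a $\Lambda$-regular sequence in the maximal ideal.
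Let $G$ and $H$ be bounded complexes of finitely generated projective $\Lambda$-modules with $\Hom(H,H[i]) = 0$ for $i > 0$.
Then $H/\mathbf{c}$ has the same property over $\Lambda/\mathbf{c}$, and $G/\mathbf{c} \simeq H/\mathbf{c}$ implies $G \simeq H$.
\end{lem}

\begin{proof}
The sequence $\mathbf{c}$ is regular on the terms of $\mathcal{H} := \Hom^{\bullet}(G,H)$, and $\mathcal{H}/\mathbf{c} = \Hom^{\bullet}(G/\mathbf{c},H/\mathbf{c})$.
By the long exact sequences and Nakayama's lemma, $H^{>0}(\mathcal{H}) = 0$ if and only if $H^{>0}(\mathcal{H}/\mathbf{c}) = 0$, and then $H^0(\mathcal{H}) \to H^0(\mathcal{H}/\mathbf{c})$ is surjective.
Taking $G = H$ gives the first claim.
It follows that an isomorphism $G/\mathbf{c} \simeq H/\mathbf{c}$ lifts to a map $G \to H$.
Its cone is acyclic, again by Nakayama's lemma.
\end{proof}

\section{The local model} \label{sect local}

\subsection{A toric sixfold}
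Let $S = \CC[x_i,y_i,z_i,w_i]_{i=1,2}$ be graded by \eqref{grading}, and let $S_{a,b}$ be its part of degree $(a,b)$.
Put $R_0 = S_{0,0}$ and $X_0 = \Spec R_0$.
Let $Y_0^{\pm} \to X_0$ be the GIT quotient of $\Spec S$ by $\Gm^2$ for the character $\pm(1,1)$.

We view $\Spec S$ as the space of representations of dimension $(1,1,1)$ of the quiver with vertices $0,1,2$ and arrows
\[ x_i : 0 \to i, \qquad y_i : i \to 0, \qquad z_i : 2 \to 1, \qquad w_i : 1 \to 2 \qquad (i = 1,2). \]
Then $X_0$ parametrizes semisimple representations, and is stratified as
\[ X_0 = U_0 \sqcup B_0 \sqcup B_1 \sqcup B_2 \sqcup \{o\}. \]
Here $U_0$ consists of the simple representations, $B_i$ consists of the sums of the simple at the vertex $i$ and a two-dimensional simple, and $o$ is the origin.

For $d = 1,2$, grade $\CC[p_0,\dots,p_d,q_0,\dots,q_d]$ by $\deg p_i = 1 = -\deg q_i$.
Let $I_k$ be the part of degree $k$, and put $C_d = \Spec I_0$.
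The resolution $\wt{C}_d = \{p \neq 0\}/\Gm$ of $C_d$ is one side of the standard flop, and its fiber over the vertex is $\PP^d$.
We have $\Hom(I_j,I_k) = I_{k-j}$.

\begin{lem} \label{lem geometry}
\begin{enumerate}
\item[(1)] $X_0$ is Gorenstein of dimension six, and $Y_0^{\pm}$ are small projective resolutions with trivial canonical bundle.
They are isomorphisms over $U_0$.
\item[(2)] Over $\{x_2y_2 \neq 0\} \supset B_1$, the morphism $Y_0^+ \to X_0$ is $\wt{C}_2 \times B_1 \to C_2 \times B_1$, and $S_{a,b}$ is the pull-back of $I_a$.
The same holds over $\{x_1y_1 \neq 0\} \supset B_2$, with $I_b$ in place of $I_a$.
\item[(3)] The open sets $\{z_iw_j \neq 0\}$ cover $B_0$.
Over each of them, $Y_0^+ \to X_0$ is the product of $\wt{C}_1 \to C_1$ with an open subset of $B_0$, and $S_{a,b}$ is the pull-back of $I_{a+b}$.
\item[(4)] For $i = 1,2$, the closure $E_i \subset Y_0^+$ of the preimage of $B_i$ is $\PP^2 \times \overline{B_i}$, where $\overline{B_i} = B_i \cup \{o\} \simeq \Aff^1$.
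The threefolds $E_1$ and $E_2$ meet transversally in one point.
The fiber of $Y_0^+$ over $o$ is the union of the planes $F_i := \PP^2 \times \{o\} \subset E_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Exchanging $x$ with $y$ and $z$ with $w$ reverses the grading, so it suffices to treat $Y_0^+$.
The semistable locus is the union of the five open sets
\[ \{x_1x_2 \neq 0\}, \qquad \{x_1w_j \neq 0\}, \qquad \{x_2z_j \neq 0\}. \]
In each case the degrees of the two variables form a basis of $\ZZ^2$.
Thus $Y_0^+$ is covered by five copies of $\Aff^6$.
Its canonical bundle is trivial because the degrees of all the variables add up to zero.
A simple representation is stable and has a closed orbit, so $Y_0^+ \to X_0$ is an isomorphism over $U_0$.

Where $x_2y_2 \neq 0$, we normalize $x_2 = 1$.
The remaining $\Gm$ has weight $1$ on $x_1,z_1,z_2$ and weight $-1$ on $y_1,w_1,w_2$, and stability means $(x_1,z_1,z_2) \neq 0$.
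This gives (2).
Where $z_iw_j \neq 0$, we normalize $z_i = 1$.
The remaining $\Gm$ has weight $1$ on $x_1,x_2$, weight $-1$ on $y_1,y_2$ and weight $0$ on the other variables, and stability means $(x_1,x_2) \neq 0$.
This gives (3).

We have $E_1 = \{y_1 = w_1 = w_2 = 0\}$ and $E_2 = \{y_2 = z_1 = z_2 = 0\}$.
On $E_1$, stability means $x_2 \neq 0$ and $(x_1,z_1,z_2) \neq 0$, so $E_1 = \PP^2 \times \Aff^1$, and likewise for $E_2$.
They meet only in the chart $x_1 = x_2 = 1$, where they are complementary coordinate subspaces.
A stable representation lies over $o$ if and only if its nonzero arrows form no oriented cycle.
This means that $y = 0$ and that $w = 0$ or $z = 0$, which proves (4).

The preimages of $B_0,B_1,B_2,o$ have dimensions $4,3,3,2$, so the resolution is small.
Hence the toric variety $X_0$ has trivial canonical class and is Gorenstein.
\end{proof}

\subsection{A tilting bundle and its mutation}
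Put
\[ M^{\flat} := S_{0,0} \oplus S_{1,0} \oplus S_{0,1}, \qquad N := S_{1,-1} \oplus S_{-1,1}, \qquad M := M^{\flat} \oplus N. \]
Let $\Xi \subset \ZZ^2$ be the set of these five degrees.
Let $\stsh(\chi)$ be the line bundle on $Y_0^{\pm}$ with module of sections $S_{\chi}$, and put $T^{\pm} = \bigoplus_{\chi \in \Xi} \stsh(\chi)$.

\begin{lem}
$T^{\pm}$ is a tilting bundle on $Y_0^{\pm}$. In particular, $M$ gives an NCCR of $R_0$.
\end{lem}

\begin{proof}
We use the following case of \cite[Theorem 1.2]{HLS20}.
Let a torus act faithfully on a self-dual representation with weights $\beta_i$, and put $\nabla = \frac{1}{2}\sum_i [0,\beta_i]$.
If the boundary of $\delta + \nabla$ contains no lattice point, then the characters in $\delta + \nabla$ give a tilting bundle on every GIT quotient whose semistable points have finite stabilizers.
Here
\[ \nabla = \{ (a,b) \mid |a| \leq 3/2, \ |b| \leq 3/2, \ |a+b| \leq 1 \}, \]
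and $\delta = (1/4,1/4)$ gives the set $\Xi$.
\end{proof}

Choose approximation sequences that are homogeneous for the total degree of $S$, and put
\[ M^{\mu} := M^{\flat} \oplus N_4, \qquad G := M^{\flat} \oplus G_4. \]

\begin{lem} \label{lem local G}
Let $x$ be a closed point of a variety smooth over $X_0$, not lying over $o$.
We keep the same names for the pull-backs of modules and complexes to the local ring at $x$.
\begin{enumerate}
\item[(1)] If $x$ lies over $U_0 \cup B_0$, then $\add G = \add M$.
\item[(2)] If $x$ lies over $B_i$ with $i = 1$ or $2$, then $\add G = \add(I_0 \oplus I_1 \oplus J)$ for a complex $J$ with $H^0(J) = I_{-1}$.
For $j \in \{-1,0,1\}$ and $l \neq 0$, the module $\Hom(I_j,J[l])$ is zero unless $(j,l) = (-1,4)$, in which case it is the pull-back of $\stsh_{B_i}$.
Moreover, $N_4$ is the direct sum of $I_{-1}$ and an object of $\add M^{\flat}$.
\end{enumerate}
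In particular, $M^{\mu} \sim_x M$.
\end{lem}

\begin{proof}
Over $U_0$ all the $S_{\chi}$ are free, and over $B_0$ we have $N \simeq I_0^{\oplus 2}$.
So $N \in \add M^{\flat}$, the approximation sequences split, and (1) follows.

Over $B_1$ or $B_2$ we have $\add M^{\flat} = \add(I_0 \oplus I_1)$ and $N \simeq I_1 \oplus I_{-1}$.
The Koszul complexes of $q$ and $p$ give exact sequences
\begin{gather*}
0 \to I_{k+3} \to I_{k+2}^{\oplus 3} \to I_{k+1}^{\oplus 3} \to I_k \to \CC[p]_k \to 0, \\
0 \to I_{k-3} \to I_{k-2}^{\oplus 3} \to I_{k-1}^{\oplus 3} \to I_k \to \CC[q]_k \to 0.
\end{gather*}
Splicing the first for $k = -1$ with the second for $k = 2$, we obtain a complex
\[ J := [\, I_0^{\oplus 3} \to I_1^{\oplus 3} \to I_1^{\oplus 3} \to I_0^{\oplus 3} \to I_{-1} \,] \]
in degrees $0,\dots,4$, with $H^0(J) = I_{-1}$.
Applying $\Hom(I_j,-)$ replaces $k$ by $k-j$.
For $j \in \{-1,0,1\}$ we have $\CC[q]_{2-j} = 0$, while $\CC[p]_{-1-j}$ is $\CC$ for $j = -1$ and zero otherwise.
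This computes $\Hom(I_j,J[l])$, and shows that $J$ is built from approximation sequences.
Now (2) follows from Lemma \ref{lem mutation} (2).
The Krull--Schmidt theorem applies because each $I_k$ has a local endomorphism ring.
\end{proof}

\section{The variety and its resolutions} \label{sect global}

\subsection{The commutative resolutions}
Fix $n \geq 7$, and let $Z_0 = \Gm \times \Aff^{n-7}$, with coordinate $t$ on the first factor.
Put $h = x_1y_1 + x_2y_2 + z_1w_1 \in R_0$ and
\[ W := \{ u^2 = 1 + h \} \subset X_0 \times Z_0 \times \Gm, \]
where $u$ is the coordinate on the last factor.
This is an \'etale double cover of the open set $\{1 + h \neq 0\} \subset X_0 \times Z_0$, with covering involution $\iota : u \mapsto -u$.

The restrictions of $1+h$ to $B_0$, $B_1$, $B_2$ are $1 + z_1w_1$, $1 + x_2y_2$, $1 + x_1y_1$.
None of them is a square in the function field of the stratum.
Hence \textit{the preimage of each $B_i$ in $W$ is irreducible}.
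In particular the cover is connected, and $W$ is a normal variety.

Let $\sigma$ be the involution $x_1 \leftrightarrow x_2$, $y_1 \leftrightarrow y_2$, $z_i \leftrightarrow w_i$, $t \mapsto -t$, which fixes the other coordinates.
It exchanges the two entries of the degree.
So it acts on $Y_W^{\pm} := Y_0^{\pm} \times_{X_0} W$, preserves $M^{\flat}$, $N$ and $T^{\pm}$, and exchanges $E_1$ with $E_2$.
It acts freely on $W$ and commutes with $\iota$.
We define
\[ X = \Spec R := W/\sigma, \qquad Y^{\pm} := Y_W^{\pm}/\sigma, \]
and write $\pi$ for each of the \'etale quotient maps.
Let $Z^{\pm} \subset X$ be the image of $\{o\} \times Z_0 \times \{\pm 1\}$, and put $Z = Z^+ \sqcup Z^-$.
The involution $\iota$ of $X$ exchanges $Z^+$ and $Z^-$.

For an $R_0$-module $L$, put $\wt{L} := \pi_* L_W$.
We use the same notation for complexes and for bundles on $Y_0^{\pm}$.
We have $\iota^*\wt{L} \simeq \wt{L}$ and $\pi^*\wt{L} \simeq L_W \oplus \sigma^*L_W$.
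By adjunction,
\begin{equation} \label{adjunction}
\Hom_R(\wt{L}_1,\wt{L}_2) \simeq \Hom_{R_0}(L_1 \oplus \sigma^*L_1,L_2) \otimes_{R_0} \stsh(W).
\end{equation}
Put $\Lambda := \End_R(\wt{M})$.

\begin{prop} \label{prop X}
$X$ is an \'etale locally toric affine variety of dimension $n$ with terminal Gorenstein singularities.
Its projective crepant resolutions are exactly $Y^+$ and $Y^-$.
They are small, and $\wt{T}^{\pm}$ is a tilting bundle on $Y^{\pm}$ with endomorphism algebra $\Lambda$.
\end{prop}

\begin{proof}
The relatively ample bundle $\stsh(\pm(1,1))$ descends to $Y^{\pm}$.
So by Lemma \ref{lem geometry}, $Y^{\pm}$ are small projective resolutions of the Gorenstein variety $X$, and $X$ is terminal.
The pull-back $T_W^{\pm}$ of $T^{\pm}$ to $Y_W^{\pm}$ is tilting by flat base change.
Since $\RHom(\wt{T}^{\pm},-) = \RHom(T_W^{\pm},\pi^*(-))$ and $\pi^*\wt{T}^{\pm} \simeq (T_W^{\pm})^{\oplus 2}$, the bundle $\wt{T}^{\pm}$ is tilting.

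All the lines in the planes contracted by $Y^+ \to X$ are numerically equivalent.
Indeed, on $Y_W^+$ these planes form two irreducible families, and $\sigma$ exchanges them.
The fibers over $B_0$ form one irreducible family of curves, which specialize to curves over $Z$.
Thus $Y^+$ has relative Picard number one over $X$.

Any projective crepant resolution $Y'$ of $X$ is small, so $Y' = \Proj \bigoplus_{k \geq 0} R(kD)$ for a Weil divisor $D$ that is not $\mathbb{Q}$-Cartier.
On $Y^+$, the divisor $D$ is numerically equivalent over $X$ to $\stsh(c,c)$ for some $c \in \ZZ$.
By the base point free theorem, a multiple of the difference is pulled back from $X$.
Hence $c \neq 0$, and $Y'$ is $Y^+$ or $Y^-$ according to the sign of $c$.
\end{proof}

\subsection{The non-commutative resolution}
By \eqref{adjunction}, the functor $L \mapsto \wt{L}$ takes our approximation sequences to approximation sequences for $\wt{M}^{\flat}$.
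So by Lemma \ref{lem mutation}, $\wt{G}$ is a tilting complex over $\Lambda$, its endomorphism algebra is the NCCR
\[ \Gamma := \End_R(\wt{M}^{\mu}), \]
and $\add \pi^*\wt{G} = \add G_W$.
By Lemma \ref{lem local G}, we have $\wt{M}^{\mu} \sim_x \wt{M}$ for $x \notin Z$.

Choose $g \in R$ with $g = 1$ on $Z^+$ and $g = 0$ on $Z^-$.
Then $X$ is covered by the affine open sets
\[ V := \{g \neq 0\}, \qquad V' := \{g \neq 1\}, \]
and $V \cap Z = Z^+$, $V' \cap Z = Z^-$.

\begin{prop} \label{prop glue}
There is a reflexive $R$-module $M'$ such that
\[ M' \sim_x \wt{M} \ \text{ for } x \notin Z^-, \qquad M' \sim_x \wt{M}^{\mu} \ \text{ for } x \notin Z^+. \]
The algebra $\Lambda' := \End_R(M')$ is an NCCR, and it is derived equivalent to $Y^{\pm}$ over $V$ and over $V'$.
\end{prop}

\begin{proof}
The algebra $\End_{R_0}(M)$ has finite global dimension, and is non-negatively graded by the total degree with degree zero part $\CC^5$.
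A minimal graded projective resolution of $\Hom(M,N_4)$ therefore gives a sequence
\[ 0 \to L_s \to \cdots \to L_0 \to N_4 \to 0 \]
that is exact under $\Hom(M,-)$, where each $L_i$ is a direct sum of modules $S_{\chi}$ with $\chi \in \Xi$.
By \eqref{adjunction}, the induced sequence on $X$ is exact under $\Hom(\wt{M},-)$.
It is split on every affine open subset of $X \setminus Z$, because $\wt{N}_4 \in \add \wt{M}$ there.

Put $N' := \wt{S}_{1,-1} \simeq \wt{S}_{-1,1}$.
Collecting even and odd terms, we find integers $c,c' \geq 0$ and modules $Q,Q' \in \add \wt{M}^{\flat}$ such that
\[ \wt{N}_4 \oplus N'^{\oplus c} \oplus Q \simeq N'^{\oplus c'} \oplus Q' \]
on every such open set.
At a point of $W$ over $B_1$, the summand $I_{-1}$ occurs twice in $\pi^*\wt{N}_4$, once in $\pi^*N'$, and not at all in $\pi^*\wt{M}^{\flat}$.
Hence $c' = c+2$.
Put
\[ M_1 := N'^{\oplus 2} \oplus Q' \oplus \wt{M}^{\flat}, \qquad M_2 := \wt{N}_4 \oplus Q \oplus \wt{M}^{\flat}. \]
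Then $\add M_1 = \add \wt{M}$ and $\add M_2 = \add \wt{M}^{\mu}$.

Now restrict to $V \cap V'$.
There we have $M_1 \oplus N'^{\oplus c} \simeq M_2 \oplus N'^{\oplus c}$, and for some $e \geq 1$ the module $N'^{\oplus c}$ is a summand of both $M_1^{\oplus e}$ and $M_2^{\oplus e}$.
Thus $M_1 \oplus M_i^{\oplus e} \simeq M_2 \oplus M_i^{\oplus e}$ for $i = 1,2$.
Replacing one summand at a time, we get
\[ M_1^{\oplus 2e} \simeq M_1^{\oplus e} \oplus M_2^{\oplus e} \simeq M_2^{\oplus 2e} \quad \text{on } V \cap V'. \]
Let $M'$ be obtained by gluing $M_1^{\oplus 2e}$ on $V$ to $M_2^{\oplus 2e}$ on $V'$.
Then $\Lambda'$ is Morita equivalent to $\Lambda$ over $V$ and to $\Gamma$ over $V'$, linearly over the base.
All the claims follow.
\end{proof}

\subsection{Tilting complexes along the strata}
Since $\iota^*\wt{M} \simeq \wt{M}$, the involution $\iota$ acts on $\D(\Lambda) = \K(\add \wt{M})$.

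\begin{prop} \label{prop invariant}
For every tilting complex $H$ over $\Lambda$ and every closed point $x \in X \setminus Z$, we have $\iota^*H \sim_x H$.
\end{prop}

\begin{proof}
We may pull $H$ back to $W$ and take $x \in W$.
By Lemma \ref{lem geometry}, the image of $x$ in $X_0$ has an affine neighborhood $C \times B$ with the following properties.
The factor $C$ is a point, $C_1$ or $C_2$.
The subset $\{\text{vertex}\} \times B$ is open in the stratum of $x$ and contains the image of $x$.
On $C \times B$, the algebra $\End(M)$ is pulled back from a maximal Cohen--Macaulay $\stsh(C)$-algebra $\Lambda_C$.

Let $B' \subset W$ be the preimage of $\{\text{vertex}\} \times B$.
It is smooth and irreducible, and contains $x$ and $\iota(x)$.
Choose a homogeneous system of parameters $\mathbf{a}$ of $\stsh(C)$.
An \'etale cover extends uniquely to a nilpotent thickening.
So the subscheme $\{\mathbf{a} = 0\}$ of the preimage of $C \times B$ is
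\[ \Spec(\stsh(C)/\mathbf{a}) \times B', \]
with $\iota$ acting on the second factor only.
Thus $\overline{H} := H/\mathbf{a}$ is a family of perfect complexes $\overline{H}(b)$ over the finite-dimensional algebra $\Lambda_C/\mathbf{a}$, parametrized by $b \in B'$.

By Lemma \ref{lem rigid}, $\overline{H}$ has no self-extensions of positive degree.
Apply the same lemma to a regular system of parameters of $\stsh_{B',b}$.
It shows that $\overline{H}$ is isomorphic near $b$ to the constant family with fiber $\overline{H}(b)$.
Since $B'$ is connected, $\overline{H}(x) \simeq \overline{H}(\iota(x))$.

Let $\mathbf{b}$ be a regular system of parameters of $B \times Z_0$ at the image of $x$.
The reductions of $H_x$ and $(\iota^*H)_x$ modulo $(\mathbf{a},\mathbf{b})$ are $\overline{H}(x)$ and $\overline{H}(\iota(x))$.
Lemma \ref{lem rigid} now gives $H_x \simeq (\iota^*H)_x$.
\end{proof}

\section{Multiplicities of invertible kernels} \label{sect mult}

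Put $\wh{V} := \pi^{-1}(V) \subset W$ and $\wh{Y} := Y_0^+ \times_{X_0} \wh{V}$.
This is a smooth $n$-fold with trivial canonical bundle.
From now on, $E_i$ and $F_i$ denote the preimages in $\wh{Y}$ of the subvarieties in Lemma \ref{lem geometry} (4).
The preimage of $o$ in $\wh{V}$ is a single copy of $Z_0$.
Therefore
\[ A_i := E_i \times_{\wh{V}} E_i \quad (i = 1,2), \qquad D_{12} := F_1 \times_{Z_0} F_2, \qquad D_{21} := F_2 \times_{Z_0} F_1 \]
are irreducible subvarieties of $\wh{Y} \times \wh{Y}$, with $\dim A_i = n-1$ and $\dim D_{ij} = n-2$.
Together with the diagonal $\Delta$, they are the five irreducible components of
\[ \Sigma := \Delta \cup A_1 \cup A_2 \cup D_{12} \cup D_{21}. \]
This set is the union of $\Delta$ and the part of $\wh{Y} \times_{\wh{V}} \wh{Y}$ lying over $\overline{B_1} \cup \overline{B_2}$.
In particular it is an equivalence relation, and it is proper over both factors.
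So the kernels in $\D(\wh{Y} \times \wh{Y})$ supported on $\Sigma$ are closed under the convolution
\[ \cP * \cQ := Rp_{13*}(p_{12}^*\cP \otimes^{L} p_{23}^*\cQ). \]
For such a kernel $\cP$ and a component $\Sigma'$ of $\Sigma$, let $\mult_{\Sigma'}(\cP)$ be the alternating sum of the lengths of the cohomology sheaves of $\cP$ at the generic point of $\Sigma'$.
We write
\[ r := \mult_{\Delta}, \qquad k_i := \mult_{A_i}, \qquad m_{ij} := \mult_{D_{ij}}. \]
These are additive functions on the Grothendieck group $G_0(\Sigma)$.

\begin{lem} \label{lem product}
For kernels $\cP$ and $\cQ$ supported on $\Sigma$, we have
\[ m_{12}(\cP * \cQ) = r(\cP)\,m_{12}(\cQ) + m_{12}(\cP)\,r(\cQ) + k_1(\cP)\,k_2(\cQ). \]
\end{lem}

\begin{proof}
Both sides are bilinear on $G_0(\Sigma)$.
So we may assume that $\cP$ and $\cQ$ are the structure sheaves of irreducible subvarieties $\Sigma_1, \Sigma_2 \subset \Sigma$.
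The formula is clear if one of them is $\Delta$.
Assume that neither is, so that both have dimension at most $n-1$.
The right hand side is then $1$ if $(\Sigma_1,\Sigma_2) = (A_1,A_2)$, and $0$ otherwise.

On a smooth variety, the filtration of rational $K$-theory with supports by codimension is multiplicative \cite[Theorem C]{GS87}.
Proper push-forward does not increase the dimension of supports.
Hence in $G_0(\Sigma) \otimes \mathbb{Q}$, the class of $\cP * \cQ$ is a combination of classes of subvarieties of dimension at most $\dim \Sigma_1 + \dim \Sigma_2 - n$.
So the left hand side vanishes unless $\dim \Sigma_1 = \dim \Sigma_2 = n-1$.

In the remaining case, each $\Sigma_i$ is $A_1$, $A_2$ or a divisor in $\Delta$.
If one of them lies in $\Delta$, then $\cP * \cQ$ is supported on the other.
For the pairs $(A_i,A_i)$ and $(A_2,A_1)$, it is supported on $A_i$ and on $D_{21}$, respectively.
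None of these sets contains $D_{12}$.

Finally, take $(\Sigma_1,\Sigma_2) = (A_1,A_2)$.
The projections $A_i \to E_i$ are $\PP^2$-bundles, and $E_1$ and $E_2$ meet transversally along a copy of $Z_0$.
So the fiber product $A_1 \times_{\wh{Y}} A_2$ is Tor-independent and equal to $\PP^2 \times \PP^2 \times Z_0$.
It maps isomorphically onto $D_{12}$.
Thus $\stsh_{A_1} * \stsh_{A_2} \simeq \stsh_{D_{12}}$.
\end{proof}

\begin{thm} \label{thm relation}
Let $\cP$ be a kernel supported on $\Sigma$ that is invertible under convolution and has $r(\cP) = 1$.
Then
\[ m_{12}(\cP) + m_{21}(\cP) = k_1(\cP)\,k_2(\cP). \]
If in addition $(\sigma \times \sigma)^*\cP \simeq \cP$, then $k_1(\cP)$ is even.
\end{thm}

\begin{proof}
Let $\cP^{\dagger}$ be the transpose of $\cP^{\vee}[n]$, where $\cP^{\vee}$ is the derived dual.
By Grothendieck duality, the functor $(-) * \cP^{\dagger}$ is right adjoint to the autoequivalence $(-) * \cP$ of $\D(\wh{Y} \times \wh{Y})$.
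Hence $\cP * \cP^{\dagger} \simeq \stsh_{\Delta}$.

Over a regular local ring of dimension $c$, taking the derived dual multiplies the alternating sum of lengths by $(-1)^c$.
The codimensions of $\Delta$, $A_i$ and $D_{ij}$ are $n$, $n+1$ and $n+2$.
Transposition fixes $\Delta$ and $A_i$, and exchanges $D_{12}$ with $D_{21}$.
Therefore
\[ r(\cP^{\dagger}) = 1, \qquad k_2(\cP^{\dagger}) = -k_2(\cP), \qquad m_{12}(\cP^{\dagger}) = m_{21}(\cP). \]
Since $m_{12}(\stsh_{\Delta}) = 0$, Lemma \ref{lem product} gives the relation.

The involution $\sigma \times \sigma$ exchanges $A_1$ with $A_2$, and $D_{12}$ with $D_{21}$.
For an invariant kernel, the relation thus reads $2m_{12}(\cP) = k_1(\cP)^2$.
\end{proof}

\begin{rem} \rm
The last step is the reason for dividing by $\sigma$.
Without the symmetry, $k_1 = k_2 = 1$ is allowed, with $(m_{12},m_{21}) = (1,0)$ or $(0,1)$.
By Lemma \ref{lem product}, these are the values for the two orders in which one can multiply the classes $[\stsh_{\Delta}] + [\stsh_{A_1}]$ and $[\stsh_{\Delta}] + [\stsh_{A_2}]$.
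\end{rem}

\section{Proof of the main theorem} \label{sect proof}

\subsection{The twist does not extend}

\begin{prop} \label{prop no extension}
There is no standard $\stsh(V)$-linear autoequivalence $\Psi$ of $\D(\Lambda_V)$ such that $\Psi(\Lambda_V) \sim_x \wt{G}$ for all closed points $x \in V \setminus Z^+$.
\end{prop}

\begin{proof}
Suppose that $\Psi$ exists.
We construct a kernel that violates Theorem \ref{thm relation}.

\vspace{2mm}
\noindent
\textbf{Step 1. An invariant kernel.}
The bundle $(\wt{T}^+)^{\vee} \boxtimes \wt{T}^+$ is tilting on $Y_V^+ \times Y_V^+$.
It identifies kernels with complexes of $\Lambda_V$-bimodules, and convolution with the derived tensor product.
So $\Psi$ is given by an invertible kernel $\cP_0$.
By linearity, $\cP_0$ and its inverse are supported on $Y_V^+ \times_V Y_V^+$.

The pull-back $(\pi \times \pi)^*\cP_0$ is supported on the disjoint union of $\wh{Y} \times_{\wh{V}} \wh{Y}$ and its translate by $1 \times \sigma$.
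Let $\cP$ be the summand supported on the first part.
Then
\[ (\sigma \times \sigma)^*\cP \simeq \cP, \qquad (1 \times \pi)_*\cP \simeq (\pi \times 1)^*\cP_0, \qquad (\pi \times 1)_*\cP \simeq (1 \times \pi)^*\cP_0. \]
By base change and the projection formula, the assignment $\cP_0 \mapsto \cP$ respects convolution, and the Fourier--Mukai functor $\Phi$ of $\cP$ satisfies $\Phi \pi^* \simeq \pi^*\Psi$.
In particular, $\cP$ is invertible.
The automorphism of the center $\stsh(\wh{V})$ induced by $\Phi$ is the identity, since $\cP$ is supported over the diagonal of $\wh{V}$.
So $\Phi$ is $\stsh(\wh{V})$-linear.

Let $T$ be the pull-back of $T^+$ to $\wh{Y}$, and put $\wh{\Lambda} = \End(T)$.
We identify $\D(\wh{Y})$ with $\K(\add M_{\wh{V}})$.
Then $\Phi(T) \sim_x G$ for every closed point $x \in \wh{V}$ not lying over $o$.
The kernel $\cP$ corresponds to the complex of $\wh{\Lambda}$-bimodules
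\[ \mathcal{B} := \RHom(T,\Phi(T)) = \RGamma(\cP \otimes (T \boxtimes T^{\vee})). \]

\vspace{2mm}
\noindent
\textbf{Step 2. The cohomology of $\mathcal{B}$.}
Localize at a closed point $x$ not lying over $o$.
We claim that
\begin{equation} \label{images}
\Phi(\stsh(\chi)) \simeq
\begin{cases}
J & \text{if $x$ lies over $B_1 \cup B_2$ and $S_{\chi} \simeq I_{-1}$}, \\
S_{\chi} & \text{otherwise}
\end{cases}
\end{equation}
for $\chi \in \Xi$.
The endomorphism ring of $\Phi(\stsh(\chi))$ is the local ring at $x$, so $\Phi(\stsh(\chi))$ is one of the indecomposable objects of $\add G$.
Over $U_0$ there is only one such object.

Suppose that $x$ lies over some $B_i$.
Write $S_{\chi} \simeq I_{d(\chi)}$.
The map $d$ sends $\Xi$ onto the interval $\{0,1\}$ if $i = 0$, and onto $\{-1,0,1\}$ otherwise.
By Lemma \ref{lem local G}, the indecomposable objects of $\add G$ are determined by their zeroth cohomology $I_k$, where $k$ runs through the same interval.
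Write $H^0(\Phi(\stsh(\chi))) \simeq I_{d'(\chi)}$.
By Lemma \ref{lem mutation} (1) and the linearity of $\Phi$, we have
\[ I_{d'(\chi_2) - d'(\chi_1)} \simeq I_{d(\chi_2) - d(\chi_1)} \qquad (\chi_1,\chi_2 \in \Xi). \]
The modules $I_k$ are pairwise non-isomorphic, since the corresponding line bundles on the small resolution have different degrees on the fiber.
So $d' - d$ is constant.
As $d'$ takes values in the image of $d$, the constant is zero.
This proves \eqref{images}.

It follows that $H^0(\mathcal{B})$ is the bimodule $\wh{\Lambda}$, twisted on one side by an automorphism that is linear over the center and fixes the five idempotents.
Such an automorphism acts on each rank one reflexive module $\Hom(S_{\chi_1},S_{\chi_2})$ by a unit $c(\chi_1,\chi_2)$.
These units satisfy $c(\chi_1,\chi_2)c(\chi_2,\chi_3) = c(\chi_1,\chi_3)$, so the automorphism is inner.
Thus $H^0(\mathcal{B}) \simeq \wh{\Lambda}$ at $x$.

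By \eqref{images} and Lemma \ref{lem local G}, the only other cohomology of $\mathcal{B}$ at $x$ is $H^4(\mathcal{B})$, and it vanishes unless $x$ lies over $B_1 \cup B_2$.

\vspace{2mm}
\noindent
\textbf{Step 3. The multiplicities.}
By Step 2, if $x$ lies over $U_0 \cup B_0$, then $\cP \simeq \stsh_{\Delta}$ over a neighborhood of $(x,x) \in \wh{V} \times \wh{V}$.
Hence $\cP$ is supported on $\Sigma$, and $r(\cP) = 1$.

If $x$ lies over $B_1$, then truncating $\mathcal{B}$ gives an exact triangle
\[ \stsh_{\Delta} \to \cP \to \cQ \]
over a neighborhood of $(x,x)$, where $\cQ$ corresponds to $H^4(\mathcal{B})[-4]$ and is supported on $A_1$.
Localize at the generic point of the image of $A_1$ in $\wh{V} \times \wh{V}$.
The fiber of $\wh{Y} \times \wh{Y}$ over this point is $\PP^2 \times \PP^2$.
By d\'evissage, $\cQ$ defines a class $v \in K_0(\PP^2 \times \PP^2)$, whose rank is $k_1(\cP)$.

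The summands of $T$ restrict to $\stsh(-1)$, $\stsh$ and $\stsh(1)$ on $\PP^2$.
So for $i,j \in \{-1,0,1\}$, formula \eqref{images} and Lemma \ref{lem local G} (2) give the Euler characteristics
\[ \chi(v \otimes \stsh(i,-j)) = \begin{cases} 1 & \text{if } i = j = -1, \\ 0 & \text{otherwise}. \end{cases} \]
Put $(c_{-1},c_0,c_1) = (1,-2,1)$.
The class of a point of $\PP^2$ is $\sum_i c_i[\stsh(i)] = \sum_j c_j[\stsh(-j)]$.
Hence
\[ k_1(\cP) = \operatorname{rank} v = \sum_{i,j} c_ic_j \, \chi(v \otimes \stsh(i,-j)) = 1. \]
This contradicts Theorem \ref{thm relation}.
\end{proof}

\subsection{Conclusion}

\begin{thm} \label{thm main}
The category $\D(\Lambda')$ is not equivalent to $\D(Y^+) \simeq \D(\Lambda) \simeq \D(Y^-)$.
\end{thm}

\begin{proof}
Suppose that it is.
We first reduce to the $R$-linear case.
The image of $\Lambda'$ is a tilting complex on $Y^+$ whose endomorphism algebra is isomorphic to $\Lambda'$ as a $\CC$-algebra.
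By Theorem \ref{thm Rickard}, this isomorphism induces an automorphism of the center $R$.
So it becomes $R$-linear after we compose $Y^+ \to X$ with an automorphism of $X$.
The composite is again a projective crepant resolution.
By Proposition \ref{prop X}, it is isomorphic over $X$ to $Y^+$ or $Y^-$, and its derived category is $R$-linearly equivalent to $\D(\Lambda)$.
Hence there is a tilting complex $H$ over $\Lambda$ with an isomorphism of $R$-algebras
\[ \End(H) \simeq \End_R(M'). \]

We obtain $R$-linear equivalences $\add M' \simeq \add H$ and $\add \iota^*M' \simeq \add \iota^*H$.
The open set $V$ does not meet $Z^-$, and $\iota(V)$ does not meet $Z^+$.
So Proposition \ref{prop glue} gives
\[ \add M'_V = \add \wt{M}_V, \qquad \add (\iota^*M')_V = \add \wt{M}^{\mu}_V. \]
Therefore there are tilting complexes $H_1$ and $H_2$ over $\Lambda_V$ with
\[ \add H_1 = \add H_V, \qquad \add H_2 = \add (\iota^*H)_V, \]
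and with $\stsh(V)$-algebra isomorphisms $\End(H_1) \simeq \Lambda_V$ and $\End(H_2) \simeq \Gamma_V$.
Theorem \ref{thm Rickard} provides standard $\stsh(V)$-linear equivalences
\[ \Phi_1 : \D(\Lambda_V) \to \D(\Lambda_V), \qquad \Phi_2, \Phi_3 : \D(\Gamma_V) \to \D(\Lambda_V) \]
with $\Phi_1(\Lambda_V) = H_1$, $\Phi_2(\Gamma_V) = H_2$ and $\Phi_3(\Gamma_V) = \wt{G}_V$.
Put $\Psi := \Phi_3\Phi_2^{-1}\Phi_1$.

Let $x \in V \setminus Z^+$ be a closed point.
By Proposition \ref{prop invariant} we have $H_1 \sim_x H_2$, and hence
\[ \Psi(\Lambda_V) = \Phi_3\Phi_2^{-1}(H_1) \sim_x \Phi_3\Phi_2^{-1}(H_2) = \wt{G}_V. \]
This contradicts Proposition \ref{prop no extension}.
\end{proof}

\end{document}
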